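\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cardy}{\operatorname{cardy}}
\newcommand{\watts}{\operatorname{watts}}
\newcommand{\cratio}{\operatorname{cr}}

\title{Watts' formula for any number of crossings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In critical percolation, the formulas of Cardy and Watts give the
probabilities that a conformal rectangle is crossed by no cluster or by
exactly one, counting both colors. We find the rest of the distribution. For
every $k$, the limiting probability of $k$ disjoint crossings, or of $k$
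crossing clusters, is an explicit finite integer combination of Selberg-type
integrals. The formulas hold for site percolation on the triangular lattice
in arbitrary simply connected lattice domains. The proof shows that removing
the lowest crossing acts on these integrals by a simple recursion, and it
yields Watts' formula along the way.
\end{abstract}

\section{Crossing formulas}

Color the hexagons of a domain blue or yellow, independently with probability
$1/2$, and mark four boundary points $x_1,x_2,x_3,x_4$ in counterclockwise
order. They cut the boundary into the left side $L=[x_1,x_2]$, the bottom, the
right side $R=[x_3,x_4]$ and the top. A \emph{crossing} is a path of one color
from $L$ to $R$. There are three natural ways to count crossings:
\begin{itemize}
\item $M$, the largest number of disjoint blue crossings;
\item $N$, the number of blue clusters that contain a crossing;
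\item $K$, the number of clusters of either color that contain a crossing.
\end{itemize}
By Menger's theorem and duality, $M$ is also the first-passage time from the
bottom to the top when blue hexagons cost $1$ and yellow ones cost $0$.

Map the domain conformally to the upper half-plane, with $x_1<x_2<x_3<x_4$,
and let
\[
s=\cratio(x_1,x_2,x_3,x_4)=\frac{(x_2-x_1)(x_4-x_3)}{(x_3-x_1)(x_4-x_2)}.
\]
We use throughout the constants
\[
b=\int_0^1\frac{dy}{(y(1-y))^{2/3}}=\frac{\Gamma(1/3)^2}{\Gamma(2/3)},
\qquad c=\frac{4\pi}{\sqrt3}.
\]
Cardy \cite{Cardy92} predicted, and Smirnov \cite{Smirnov} proved, that in the
scaling limit $\Pr[N\ge1]$ is
\[
\cardy(s)=\frac1b\int_0^s\frac{du}{(u(1-u))^{2/3}}.
\]
Watts \cite{Watts} predicted that a blue cluster touches all four sides with
limiting probability
\[
\watts(s)=\cardy(s)-\frac2c\,s\;{}_3F_2\bigl(1,1,\tfrac43;2,\tfrac53;s\bigr).
\]
Dub\'edat \cite{DubWatts} proved this, and Sheffield and Wilson \cite{ShW}
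published a shorter proof due to Schramm. Watts' probability is
$\frac12\Pr[K=1]$, and the two formulas together also give $\Pr[K=0]$.

We compute the whole law of $M$, $N$ and $K$. For an integer $j\ge0$, put
\begin{equation}\label{e.param}
p=\Bigl\lceil\frac j2\Bigr\rceil,\quad
q=\Bigl\lfloor\frac{j+1}3\Bigr\rfloor,\quad \alpha=2p-j,\quad
(\beta,\beta')=\begin{cases}(1,0),&j\equiv0,\\(1,1),&j\equiv1,\\
(0,0),&j\equiv2\end{cases}\pmod 3.
\end{equation}
With $\Delta(y)=\prod_{i<l}(y_l-y_i)$, define
\begin{equation}\label{e.F}
F_j(s)=\frac{s^{j(j+1)/6}}{b^{p-q}c^{q}}\iint
\frac{\Delta(y)^{4/3}\Delta(z)^3\prod_l z_l^{\beta'}(1-z_l)^\beta}
{\prod_i y_i^{2\alpha/3}(1-sy_i)^{2\beta/3}\,\prod_{i,l}(1-sy_iz_l)^2}
\,dy\,dz,
\end{equation}
where the integral is over $0<y_1<\dots<y_p<1$ and $0<z_1<\dots<z_q<1$.
Thus $F_0=1$, $F_1=\cardy$ and $F_2(s)=c^{-1}\log\frac1{1-s}$. For $k\ge1$ set
\begin{equation}\label{e.C}
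\boxed{\;C_k(s)=\sum_{i=0}^{k-1}(-1)^i
\binom{\lfloor(k+2i-1)/3\rfloor}{i}F_{k+2i}(s).\;}
\end{equation}
The first few are
\[
C_1=F_1,\qquad C_2=F_2-F_4,\qquad C_3=F_3-F_5+F_7,\qquad
C_4=F_4-F_6+F_8-F_{10}.
\]
Our main result (Theorem~\ref{t.perc}) is that, for every $k\ge1$,
\begin{equation}\label{e.main}
\begin{gathered}
\Pr[M\ge k]\to C_k(s),\qquad \Pr[N\ge k]\to C_{2k-1}(s),\\
\Pr[K\ge k]\to2(-1)^{k-1}\Bigl(F_1-F_2+F_3+\sum_{i=1}^{k-1}(-1)^iC_i\Bigr)(s).
\end{gathered}
\end{equation}
Watts' formula is the case $\watts=F_1-2F_2+2F_3$. We prove \eqref{e.main}
for every sequence of simply connected lattice domains whose cross-ratios
converge in $(0,1)$ and whose centers move away from the boundary. Sheffield
and Wilson propose this generality for Watts' formula after their
Theorem~7.1, but do not reach it. For Cardy's formula in rough domains, see
Khristoforov and Smirnov \cite{KS}.

The number of crossing clusters has been studied since Aizenman
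\cite{Aizenman} showed that there can be more than one. Its mean was predicted
by Cardy \cite{Cardy01} and proved by Hongler and Smirnov \cite{HS}; Simmons,
Kleban and Ziff \cite{SKZ} derived the mean together with the formulas of
Cardy and Watts from conformal field theory. The decay exponents in long
rectangles are in \cite{Cardy98,SW}, and Jiang and Yao \cite{JY} found the
asymptotic mean and variance of the passage time in the opposite regime. For
the annulus, Cardy \cite{Cardy02} predicted the full distribution, and Sun, Xu
and Zhuang \cite{SXZ} proved crossing formulas. Cai \cite{Cai} recently
computed the connectivities of four boundary points, which are different
observables. We know of no earlier formula, proved or predicted, for
$\Pr[M\ge2]$, $\Pr[N\ge2]$ or $\Pr[K=2]$ in a rectangle of general shape.

The integrals \eqref{e.F} are of the kind introduced by Dotsenko and Fateev
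\cite{DF}, with both types of screening charge. Dub\'edat \cite{DubEuler} used
such integrals to build SLE martingales, and Miller and Werner \cite{MW} have
recently advocated proving exact formulas directly from explicit martingales.
The new point here is that one family of integrals is closed under removal of
the lowest crossing. We obtain no rate of convergence, and we do not treat
$\kappa\ne6$ or more than four marked points.

\section{Plan of the proof}

\begin{itemize}
\item Express the laws of $M$, $N$ and $K$ through the number of crossings of
alternating colors (Section~\ref{s.red}).
\item In the continuum, count the alternating visits of SLE$_6$ to $R$ and
$L$. The probability of $k$ visits is $T^k1$, where the operator $T$ describes
the removal of the lowest crossing (Section~\ref{s.sle}).
\item Use martingales and contour integration to show that
\begin{equation}\label{e.rec}
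TF_j=\begin{cases}F_{j+1}-F_{j+3},&j\equiv1\pmod3,\\
F_{j+1},&\text{otherwise}\end{cases}
\end{equation}
(Section~\ref{s.cg}). Iterating from $F_0=1$ gives \eqref{e.C}
(Section~\ref{s.solve}).
\item Return to the lattice, using Russo--Seymour--Welsh (RSW) estimates to
move the four sides into the interior of the domain (Section~\ref{s.perc}).
\end{itemize}

\section{Reduction to alternating crossings}\label{s.red}

A \emph{marked hexagonal domain} is a finite union of hexagons of the unit
honeycomb lattice, bounded by a simple closed curve, with four marked boundary
points, each lying in only one hexagon of the domain. We use two standard
facts (see \cite{BR}). The first is duality: either a blue path joins $L$ to
$R$, or a yellow path joins the bottom to the top, but not both. The second is
that the lowest crossing of a given color can be found without revealing any
hexagon above it.

Let $\xi_1$ be the lowest blue crossing, $\xi_2$ the lowest yellow crossing
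above $\xi_1$, $\xi_3$ the lowest blue crossing above $\xi_2$, and so on. Let
$A$ be the length of this sequence. Then $A\ge k$ exactly when there are $k$
disjoint crossings colored blue, yellow, blue, \dots\ from the bottom up.

\begin{lemma}\label{l.red}
In any marked hexagonal domain:
\begin{enumerate}
\item $M$ has the same law as $A$, and $N=\lceil A/2\rceil$;
\item $\Pr[K\ge k]=2\sum_{i\ge0}(-1)^i\Pr[A\ge k+i]$ for $k\ge1$;
\item a blue cluster touches all four sides with probability
$\frac12\Pr[K=1]$;
\item if a row of yellow hexagons is attached along the bottom, then $A$ is
the number of blue--yellow interfaces joining $L$ to $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
The number $M$ is obtained by repeatedly taking the lowest blue crossing above
the previous one. At each step the hexagons above are unrevealed, so their
colors may be reversed without changing the law. Hence $M$ and $A$ have the
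same law. This is the color switching of \cite{ADA}.

The crossing clusters are ordered from bottom to top. By duality, consecutive
ones have opposite colors and are separated by one interface from $L$ to $R$.
This gives (4). It also shows that if $K\ge1$, then $A=K$ when the lowest
crossing cluster is blue and $A=K-1$ when it is yellow. So
$N=\lceil A/2\rceil$, and by color symmetry
$2\Pr[A\ge k]=\Pr[K\ge k]+\Pr[K\ge k+1]$, which gives (2). Finally, a blue
cluster touches all four sides exactly when there is a blue crossing and no
yellow one, which gives (3).
\end{proof}

If $K'$ counts the clusters joining the bottom to the top, then duality shows
that $K=0$, $K=1$ and $K\ge2$ are equivalent to $K'\ge2$, $K'=1$ and $K'=0$,
respectively. So \eqref{e.main} also determines the joint law of $(K,K')$.

\section{Translation to SLE$_6$}\label{s.sle}

\subsection{The continuum statement}

Fix real points $x_1<x_2<x_3<x_4$ with cross-ratio $s$, so that the top is
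$\R\setminus(x_1,x_4)$. Let $\gamma$ be chordal SLE$_6$ in the upper
half-plane from $x_2$ to $\infty$. We say that $\gamma$ \emph{makes $k$
alternations} if it visits $R$, then $L$, then $R$, and so on, $k$ times in
all, before it first hits the top. By locality \cite{LSW}, the position of the
target within the top does not affect the law of $\gamma$ up to that time, so
the probability of this event depends only on $s$.

\begin{theorem}\label{t.sle}
For every $k\ge1$, the probability that $\gamma$ makes $k$ alternations is
$C_k(s)$.
\end{theorem}

The case $k=1$ is Cardy's formula for SLE$_6$ \cite{LSW}, which we take as
known.

\subsection{One crossing at a time}

Let $g_t$ be the Loewner maps of $\gamma$, so that
$\partial_tg_t(z)=2/(g_t(z)-W_t)$, where $W$ is $\sqrt6$ times a Brownian
motion, with $W_0=x_2$. Let $\tau$ be the first time that $\gamma$ hits
$\R\setminus(x_1,x_3)$. It is a.s.\ finite, and $\gamma(\tau)$ is a.s.\ not a
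marked point. For $t<\tau$, let $\lambda_t$ be the leftmost real point of
$\gamma[0,t]$, and put $a_t=g_t(\lambda_t-)$ and
\[
X_t=(g_t(x_1),a_t,W_t,g_t(x_3),g_t(x_4)),\qquad
\sigma_t=\cratio(g_t(x_1),a_t,g_t(x_3),g_t(x_4)).
\]
Thus $\sigma_t$ is the cross-ratio of the unexplored domain with left side
$[x_1,\lambda_t]$ and right side $R$. By monotonicity of extremal length,
$\sigma_t$ is nonincreasing. Let $s'\le s$ be its limit as $t\uparrow\tau$.

If $\gamma(\tau)$ is on the top, the curve separates these two sides at time
$\tau$, and $s'=0$. If $\gamma(\tau)\in R$, then $g_t(x_3)-W_t\to0$ while the
other gaps in $X_t$ stay positive, and $s'>0$ is the cross-ratio of the
remaining domain with corners $x_1,\lambda_\tau,\gamma(\tau),x_4$. For $f$
bounded on $(0,s]$, define
\[
Tf(s)=\E[f(s');\,s'>0].
\]
By locality this also depends only on $s$, and $T1=\cardy$.

\begin{lemma}\label{l.T}
The probability of $k$ alternations is $T^k1(s)$. If $f$ is bounded on
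$(0,s]$, then $T^kf(s)\to0$ as $k\to\infty$.
\end{lemma}

\begin{proof}
On the event $s'>0$, the rest of the curve is an SLE$_6$ started from the
bottom right corner of a domain with cross-ratio $s'$. It must now visit the
left side, then the right side, and so on. Reflection preserves the
cross-ratio and the law of SLE$_6$, so the first claim follows by induction.
Since $s'\le s$, we have $|T^kf(s)|\le\cardy(s)^k\sup_{(0,s]}|f|$, which gives
the second.
\end{proof}

\subsection{Computing $T$ with martingales}

Let $\tau_\delta$ be the first time that $W_t$ is within $\delta$ of
$g_t(x_1)$ or $g_t(x_3)$, or that $t+|W_t|\ge1/\delta$. Then
$\tau_\delta\uparrow\tau$ as $\delta\downarrow0$, and $X_t$ is bounded up to
time $\tau_\delta$.

\begin{lemma}\label{l.stop}
Let $G(x_1,a,w,x_3,x_4)$ be defined for $x_1<a\le w\le x_3<x_4$ with $a<x_3$,
and invariant under M\"obius maps that preserve this order. Suppose that
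\begin{enumerate}
\item $G(0,a,w,1,2)$ is continuous, and tends to $0$ as $a\to0$, uniformly
in $w$;
\item $G(X_{t\wedge\tau_\delta})$ is a martingale for each $\delta>0$.
\end{enumerate}
Let $f_0$ and $f_1$ be the restrictions of $G$ to $w=a$ and to $w=x_3$, viewed
as functions of $\cratio(x_1,a,x_3,x_4)$. Then $f_0=Tf_1$.
\end{lemma}

\begin{proof}
By (1) and the bound $\sigma_t\le s$, the process $G(X_t)$ is bounded on
$[0,\tau)$. As $t\uparrow\tau$ it tends to $f_1(s')$ if $s'>0$, and to $0$
otherwise. It starts at $f_0(s)$. Apply optional stopping at $\tau_\delta$ and
let $\delta\to0$.
\end{proof}

We will also use the following consequence of the formula
$g_t'(u)=\exp(-\int_0^t2(g_r(u)-W_r)^{-2}dr)$. At real points not yet
swallowed, $g_t'$ lies in $(0,1]$ and increases with the distance from the
hull. So if $u$ lies between the hull and a real point $x$, then
$|g_t(x)-g_t(u)|\ge g_t'(u)|x-u|$, and hence
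\begin{equation}\label{e.gprime}
g_t'(u)\,|g_t(x)-g_t(u)|^{-2/3}\le|x-u|^{-2/3}.
\end{equation}

\section{Coulomb gas martingales}\label{s.cg}

\subsection{The integrals}

For finitely many real points $\zeta$ carrying \emph{charges} $\nu_\zeta$ with
sum $1$, let
\[
\Phi=\prod_{\{\zeta,\zeta'\}}|\zeta-\zeta'|^{\nu_\zeta\nu_{\zeta'}/3},
\qquad h_\zeta=\frac{\nu_\zeta(\nu_\zeta-1)}6 .
\]
We use charges $0$ and $1$, for which $h=0$, and charges $-2$ and $3$, for
which $h=1$. The product $\Phi$ has two standard properties, each checked by
direct calculation. First, for any real M\"obius map $\mu$,
\begin{equation}\label{e.mob}
\Phi(\mu(\cdot))\prod_\zeta|\mu'(\zeta)|^{h_\zeta}=\Phi(\cdot).
\end{equation}
Second, if the point $w$ has charge $1$, then
\begin{equation}\label{e.pde}
3\partial_w^2\Phi+\sum_{\zeta\ne w}\Bigl(\frac2{\zeta-w}\,\partial_\zeta\Phi
-\frac{2h_\zeta}{(\zeta-w)^2}\,\Phi\Bigr)=0.
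\end{equation}
By It\^o's formula, any solution of \eqref{e.pde}, evaluated at $W_t$ and the
points $g_t(\zeta)$ and multiplied by $\prod g_t'(\zeta)^{h_\zeta}$, is a local
martingale until one of the points is swallowed (see \cite{SchW}).

Place charges $\eps_i\in\{0,1\}$ at the corners $x_i$, charges $-2$ at points
$u_1<\dots<u_p$ of $L$, and charges $3$ at points $v_1<\dots<v_q$ of $R$, where
$\sum\eps_i-2p+3q=1$. Define
\[
J(\eps_1\eps_2|\eps_3\eps_4;p,q)=b^{q-p}c^{-q}\iint\Phi\,du\,dv.
\]
The only singular factors have exponent $-2/3$ and occur at the ends of $L$,
so the integral converges. By \eqref{e.mob}, it is a function of $s$. Taking
$(x_1,x_2,x_3,x_4)=(0,s,1,\infty)$ and substituting $u_i=sy_i$ and
$v_l=1/z_{q+1-l}$ gives, in the notation \eqref{e.param},
\begin{equation}\label{e.FJ}
F_j=J(\alpha0|\beta\beta';p,q).
\end{equation}
Some real M\"obius map exchanges $x_1$ with $x_2$ and $x_3$ with $x_4$, so
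\begin{equation}\label{e.flip}
J(\eps_1\eps_2|\eps_3\eps_4;p,q)=J(\eps_2\eps_1|\eps_4\eps_3;p,q).
\end{equation}
We now prove three identities among these integrals. In each of them,
$e,e'\in\{0,1\}$ and the total charge is assumed to be $1$.

\subsection{Removing two charges}

\begin{lemma}\label{l.remove}
$J(11|\eps_3\eps_4;p+1,q)=J(00|\eps_3\eps_4;p,q)$.
\end{lemma}

\begin{proof}
Fix the $v_l$. The points $\zeta\in\{x_3,x_4,v_1,\dots,v_q\}$ have total charge
$2p+1$. Let $m=p+2$ and take $u_1<\dots<u_m$ in $L$. Let $\Phi_i$ be the
product with these points $\zeta$, with charge $1$ at $x_1$ and at $u_i$, and
with charge $-2$ at the other $u_l$. Put
\[
P(z)=(z-x_1)\prod_\zeta(\zeta-z)^{\nu_\zeta},\qquad
f_i=P(u_i)\prod_{l\ne i}(u_i-u_l)^{-2}.
\]
Then $\Phi_i=\Xi f_i$, where $\Xi$ is the same product with charge $-2$ at
every $u_l$. We have
$\partial_{u_i}\log\Xi=-\frac23\partial_{u_i}\log f_i$, and so
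$\partial_{u_i}\Phi_i=\frac13\Xi\,\partial_{u_i}f_i$. Now $\partial_{u_i}f_i$
is the residue at $u_i$ of $P(z)\prod_l(z-u_l)^{-2}$. Since $P$ is a polynomial
of degree $2m-2$, these residues sum to zero. Thus the vector field
$(\Phi_1,\dots,\Phi_m)$ is divergence free.

Fix $y\in(x_1,x_2)$ and apply the divergence theorem on the part of the
simplex $y<u_1<\dots<u_m<x_2$ where all gaps $u_{i+1}-u_i$ exceed $\eta$. On
the face $u_{i+1}-u_i=\eta$, with $l$ running over the other indices,
\[
\Phi_i=O\Bigl(\eta^{-2/3}\prod_l|u_i-u_l|^{2/3}\Bigr),\qquad
\frac{\Phi_{i+1}}{\Phi_i}=\frac{f_{i+1}}{f_i}
=1+O\Bigl(\eta+\sum_l\frac\eta{|u_i-u_l|}\Bigr).
\]
The flux through this face is the integral of $\pm(\Phi_i-\Phi_{i+1})$, which
is therefore $O(\eta^{1/3})$. Letting $\eta\to0$ gives
\begin{equation}\label{e.flux}
\int_{u_m=x_2}\Phi_m=\int_{u_1=y}\Phi_1,
\end{equation}
where the integrals are over the two end faces of the simplex.

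Let $y\downarrow x_1$. The left side increases to the $u$-integral in
$J(11|\eps_3\eps_4;p+1,q)$. On the right side substitute $u_2=x_1+t(y-x_1)$.
The factors among $x_1,u_1,u_2$ combine with $du_2$ to give
$(t(t-1))^{-2/3}dt$, whose integral over $(1,\infty)$ is $b$. For $l\ge3$, the
factor
\[
(u_l-x_1)^{-2/3}(u_l-y)^{-2/3}(u_l-u_2)^{4/3}
\]
is at most $1$ and tends to $1$. The factor joining $x_1,u_1,u_2$ to each
$\zeta$ is bounded and also tends to $1$. By dominated convergence, the right
side of \eqref{e.flux} tends to $b$ times the $u$-integral in
$J(00|\eps_3\eps_4;p,q)$. Integrate over the $v_l$.
\end{proof}

\subsection{Moving a charge}

\begin{lemma}\label{l.move}
If $q\ge1$, then $J(e0|1e';p,q)=TJ(e1|0e';p,q)$.
\end{lemma}

\begin{proof}
We work in the mirror image, which has the same cross-ratio. Place charges
$e'$ at $x_1$, $1$ at $w$ and $e$ at $x_4$. Let $G(x_1,a,w,x_3,x_4)$ be
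$b^{q-p}c^{-q}\iint\Phi$, with the $v_l$ now ranging over $(x_1,a)$ and the
$u_i$ over $(x_3,x_4)$. Then $f_0=J(e0|1e';p,q)$ and $f_1=J(e1|0e';p,q)$, so it
suffices to check the hypotheses of Lemma~\ref{l.stop}.

Invariance follows from \eqref{e.mob}. If $(x_1,x_3,x_4)=(0,1,2)$ and $a$ stays
away from $1$, then $\Phi$ is at most a constant times
$\prod_i((u_i-1)(2-u_i))^{-2/3}$. So $G$ is continuous and is $O(a^q)$, which
is (1).

For (2), fix ordered points $v_l\in(x_1,x_2)$ and $u_i\in(x_3,x_4)$. Let $Z_t$
be the local martingale associated with $\Phi$, with $w=W_t$, until $v_q$ is
swallowed, and let $Z_t=0$ afterwards. Up to time $\tau_\delta$, every factor
of $\Phi$ is bounded, except for those joining $u_i$ to $x_4$, and these are
controlled by \eqref{e.gprime}. Moreover, $Z_t$ contains the factor
$W_t-g_t(v_q)$, which tends to $0$ when $v_q$ is swallowed. Hence
$Z_{t\wedge\tau_\delta}$ is a bounded nonnegative martingale.

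The map $g_t$ takes the unswallowed part of $(x_1,x_2)$ onto $(g_t(x_1),a_t)$,
and the derivatives in $Z_t$ are the Jacobian of this change of variables. So
$G(X_t)=b^{q-p}c^{-q}\iint Z_t\,du\,dv$, and (2) follows from Tonelli's
theorem.
\end{proof}

\subsection{A three-term relation}

Lemma~\ref{l.move} needs a charge at $x_3$. When the corners of $R$ carry no
charge, we start the curve next to the $u_i$ instead, and let the last of them
range up to the tip.

\begin{lemma}\label{l.three}
If $p\ge2$ and $q\ge1$, then
\[
J(e1|00;p,q)=T\bigl[J(e0|10;p,q)+J(e0|11;p-1,q-1)\bigr].
\]
\end{lemma}

\begin{proof}
Place charges $e$ at $x_1$ and $1$ at $w$, and write $y=u_p$. Define
\[
\Psi=\int_{u_{p-1}}^w\Phi\,dy,\qquad
G(x_1,a,w,x_3,x_4)=b^{q-p}c^{-q}\iint\Psi\,du_1\cdots du_{p-1}\,dv,
\]
with $u_1<\dots<u_{p-1}$ in $(x_1,a)$ and $v_1<\dots<v_q$ in $(x_3,x_4)$. Then
$G$ is M\"obius invariant and $f_0=J(e1|00;p,q)$. We check the hypotheses of
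Lemma~\ref{l.stop} and then compute $f_1$.

\medskip\noindent\emph{Bounds.}
Suppose that all points lie in a bounded interval and that $x_3-a$ is bounded
below. The ordering $x_1<u_i<y<w<v_1\le v_l$ gives
\begin{gather*}
\frac{(y-u_i)^{4/3}}{(w-u_i)^{2/3}}\le(w-u_i)^{2/3},\qquad
\frac{(y-u_1)^{4/3}}{(w-u_1)^{2/3}(y-x_1)^{2/3}}\le1,\\
\frac{v_1-w}{(v_1-y)^2}\le\frac1{v_1-y},\qquad
\frac{(v_l-v_1)^3}{(v_l-y)^2}\le v_l-v_1 .
\end{gather*}
Therefore
\begin{equation}\label{e.bound}
\Phi\le\mathrm{const}\cdot(w-y)^{-2/3}(v_1-y)^{-1}\prod_{i<p}(u_i-x_1)^{-2/3}.
\end{equation}
Also $(v_1-y)^{-1}\le(w-y)^{-1/6}(v_1-x_3)^{-5/6}$. Take
$(x_1,x_3,x_4)=(0,1,2)$ and use $w-y$ as an integration variable. Dominated
convergence shows that $G$ is continuous, and $G=O(a^{1/3})$ because $p\ge2$.
This is hypothesis (1).

\medskip\noindent\emph{Martingale property.}
The terms of \eqref{e.pde} with $\zeta=y$ add up to
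$\partial_y\bigl(2\Phi/(y-w)\bigr)$. Continuing $\Phi$ analytically in $y$, we
may write $\Psi$ as a constant times an integral over a loop that starts at
$u_{p-1}$, circles $w$ and returns. On this loop we can differentiate under the
integral sign. There are no endpoint terms, since $\Phi$ vanishes to order
$4/3$ at $y=u_{p-1}$. Hence $\Psi$ satisfies \eqref{e.pde} in the remaining
variables.

Fix $u_1,\dots,u_{p-1}\in(x_1,x_2)$ and the $v_l$. Let $Z_t$ be the local
martingale associated with $\Psi$ until $u_{p-1}$ is swallowed, and let $Z_t=0$
afterwards. By \eqref{e.bound} and \eqref{e.gprime}, up to time $\tau_\delta$
we have
\[
0\le Z_t\le\mathrm{const}\cdot(W_t-g_t(u_{p-1}))^{1/3}.
\]
So $Z_{t\wedge\tau_\delta}$ is a bounded martingale, and hypothesis (2) follows
as in Lemma~\ref{l.move}.

\medskip\noindent\emph{The value at $w=x_3$.}
Set $w=x_3$, fix $u_1,\dots,u_{p-1}$ and the $v_l$, and regard $\Phi$ as a
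function of $y\in\R$. It is a constant multiple of
\[
|y-x_1|^{-2e/3}\,|y-x_3|^{-2/3}\prod_{i<p}|y-u_i|^{4/3}\prod_l(y-v_l)^{-2}.
\]
Continue it from $(u_{p-1},x_3)$ to a holomorphic function $\tilde\Phi$ on the
upper half-plane. Since the total charge is $1$, we have
$\tilde\Phi=O(|y|^{-2})$ at infinity, and $p+e\equiv0\pmod3$.

Let $\omega=e^{2\pi\mathrm i/3}$. Number the intervals into which the $u_i$ cut
$(x_1,u_{p-1})$ from right to left as $I_1,\dots,I_{p-1}$. The boundary values
of $\tilde\Phi$ are $\omega^{-i}\Phi$ on $I_i$, $\omega\Phi$ to the right of
$x_3$, and $\omega^{1-p-e}\Phi=\omega\Phi$ to the left of $x_1$. The integral
of $\omega^{-1}\tilde\Phi$ along $\R$, indented above the poles $v_l$, is zero.
Its imaginary part gives
\begin{equation}\label{e.contour}
\frac{\sqrt3}2\,\Psi=\sum_{i=1}^{p-1}\operatorname{Im}(\omega^{-i-1})
\int_{I_i}\Phi\,dy-\pi\sum_{l=1}^q\operatorname*{Res}_{y=v_l}\Phi.
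\end{equation}

Now integrate \eqref{e.contour} over $u_1,\dots,u_{p-1}$ and the $v_l$. Each
$I_i$ contributes the same ordered integral, namely $b^{p-q}c^qJ(e0|10;p,q)$.
The coefficients $\operatorname{Im}(\omega^{-i-1})$ repeat the pattern
$\frac{\sqrt3}2,0,-\frac{\sqrt3}2$. Since $p-1\equiv1$ or $2\pmod 3$, their sum
is $\frac{\sqrt3}2$.

For the residue at $v_l$, let $H(z)=\prod|z-\zeta|^{\nu_\zeta/3}$, the product
being over the points other than $y$ and $v_l$. The factors of $\Phi$ involving
$y$ or $v_l$ are $(y-v_l)^{-2}H(y)^{-2}H(v_l)^3$, which has residue
$-2H'(v_l)$. Thus the residue of $\Phi$ is $-2\partial_{v_l}\Phi^{(l)}$, where
$\Phi^{(l)}$ is the product with $y$ deleted and with charge $1$ at $v_l$. This
product vanishes when $v_l$ meets $x_3$ or a neighbor $v_{l\pm1}$. On
integrating in $v_l$, the only term that survives is the endpoint $v_q=x_4$.
So the sum of the residues integrates to
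$-2\,b^{p-q}c^{q-1}J(e0|11;p-1,q-1)$.

Since $2\pi=\frac{\sqrt3}2c$, we conclude that
$f_1=J(e0|10;p,q)+J(e0|11;p-1,q-1)$.
\end{proof}

\section{Solving the recursion}\label{s.solve}

\subsection{The formula for $k$ crossings}

\begin{proof}[Proof of Theorem~\ref{t.sle}]
Let $j\ge2$ with $j\not\equiv1\pmod3$. Write $j+1=2p'-e$ with $e\in\{0,1\}$,
and let $q$ and $\beta$ be as in \eqref{e.param}. Then
\[
F_j=J(e1|0\beta;p',q).
\]
For odd $j$ this is \eqref{e.FJ} and \eqref{e.flip}; for even $j$ we also use
Lemma~\ref{l.remove}. By Lemma~\ref{l.move} and \eqref{e.FJ},
\[
TF_j=J(e0|1\beta;p',q)=F_{j+1}.
\]
The identity $TF_0=F_1$ is Cardy's formula. If $j\equiv2$, then $\beta=0$ and
$p'\ge2$, and Lemma~\ref{l.three} gives
\[
F_j=TF_{j+1}+TF_{j-1}=F_{j+2}+TF_{j-1}.
\]
This proves \eqref{e.rec}.

By \eqref{e.rec}, the coefficient of $F_j$ in $T^k1=T^kF_0$ is a signed count
of $k$-step walks from $0$ to $j$. A walk may always step by $1$. From a site
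congruent to $1$ modulo $3$ it may instead step by $3$, at the cost of a minus
sign. A walk with $i$ long steps ends at $j=k+2i$. It passes through $1$ and
then through $\lfloor(j-1)/3\rfloor$ complete blocks of length $3$, and it is
determined by which $i$ of these blocks it takes in one step. There are such
walks only if $i\le k-1$. Hence $T^k1=C_k$, and Lemma~\ref{l.T} finishes the
proof.
\end{proof}

The integrals themselves have a probabilistic meaning.

\begin{corollary}\label{c.inv}
For $j\ge2$ and $q=\lfloor(j+1)/3\rfloor$,
\[
F_j=\sum_{i\ge0}\binom{q-1+i}{i}C_{j+2i}.
\]
In particular, $\sum_{i\ge1}(-1)^{i-1}C_i=F_1-F_2+F_3$.
\end{corollary}

\begin{proof}
By \eqref{e.rec}, $F_j=TF_{j-1}$ unless $j\equiv2$, in which case
$(1-T^2)F_j=TF_{j-1}$. By Lemma~\ref{l.T}, the latter equation gives
$F_j=\sum_{i\ge0}T^{2i+1}F_{j-1}$. By induction, $F_j=T^j(1-T^2)^{-q}1$, where
the right side is expanded in powers of $T$. The last assertion follows from
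the cases $j=2$ and $j=3$.
\end{proof}

At $s=0$ the integral in \eqref{e.F} is a product of two Selberg integrals. So
\eqref{e.C} also gives the constant in front of each power law
$C_k(s)\sim\mathrm{const}\cdot s^{k(k+1)/6}$ as $s\to0$. For example,
\[
C_2(s)\sim\frac{\sqrt3}{4\pi}\,s,\qquad
C_3(s)\sim\frac{\sqrt3}{40\pi}\,s^2,\qquad
C_4(s)\sim\frac3{140\,bc}\,s^{10/3}.
\]

\subsection{Comparison with Watts' formula}

\begin{lemma}\label{l.watts}
$F_1-2F_2+2F_3=\watts$.
\end{lemma}

\begin{proof}
In $F_3=J(10|10;2,1)$, the point $x_4$ appears only as the upper limit for
$v_1$. Take $(x_1,x_2,x_3)=(0,s,1)$, differentiate in $x_4$, multiply by
$x_4^2$ and let $x_4\to\infty$. This gives
\[
bc\,s(1-s)F_3'(s)=\int_{0<u_1<u_2<s}
\frac{(u_2-u_1)^{4/3}\,du_1\,du_2}{(u_1(1-u_1)u_2(1-u_2))^{2/3}}.
\]
Differentiate again, and use Euler's integral and Euler's transformation:
\[
c\,\bigl(s(1-s)F_3'\bigr)'
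=\tfrac25s(1-s)^{-2/3}\,{}_2F_1\bigl(\tfrac13,\tfrac23;\tfrac83;s\bigr)
=\tfrac25s(1-s)\,{}_2F_1\bigl(2,\tfrac73;\tfrac83;s\bigr).
\]
Let $d_n=(4/3)_n/(5/3)_n$, so that $d_n=d_{n-1}(3n+1)/(3n+2)$. For $n\ge1$,
the coefficient of $s^n$ on the right is
\[
\tfrac12\bigl(nd_n-(n-1)d_{n-1}\bigr)=(n+1)(d_{n-1}-d_n).
\]
Integrating from $0$ and dividing by $s(1-s)$ gives $cF_3'=\sum(1-d_n)s^n$.
Since $cF_2'=\sum s^n$, we obtain
\[
c(F_2-F_3)=\sum_{n\ge0}\frac{d_ns^{n+1}}{n+1}
=s\,{}_3F_2\bigl(1,1,\tfrac43;2,\tfrac53;s\bigr).\qedhere
\]
\end{proof}

As a numerical check, Lemma~\ref{l.watts} gives $F_3(1/2)\approx0.00660$. This
is the leading term of $C_3(1/2)$, the probability of two or more blue crossing
clusters in a square. For bond percolation on the square lattice, the
simulations of Shchur and Kosyakov \cite{ShK} gave $0.00658$.

\section{The lattice statement}\label{s.perc}

Map a marked hexagonal domain $\Omega$ conformally onto a rectangle, sending
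the marked points to the corners. Following \cite{ShW}, call the preimage of
the midpoint of the rectangle the \emph{center} of $\Omega$. Let $r(\Omega)$ be
the distance from the center to $\partial\Omega$.

\begin{theorem}\label{t.perc}
Let $\Omega_n$ be marked hexagonal domains whose cross-ratios tend to
$s\in(0,1)$ and for which $r(\Omega_n)\to\infty$. Then \eqref{e.main} holds for
every $k\ge1$, and all moments of $M$, $N$ and $K$ converge. In particular, the
probability that a blue cluster touches all four sides tends to $\watts(s)$,
and
\[
\E N\to F_1(s)+F_3(s),\qquad \E[N(N-1)]\to2F_3(s)+2F_5(s).
\]
\end{theorem}

We use the following theorem of Camia and Newman \cite[Theorem~5]{CN}. Suppose
that lattice Jordan domains, with mesh tending to $0$ and two marked boundary
points, converge to a marked Jordan domain, the boundary arcs converging
uniformly as curves. Then the exploration path between the marked points
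converges in law to SLE$_6$, in the uniform metric on curves modulo
reparametrization. To apply it we first move the sides of $\Omega_n$ inward, by
an argument in the spirit of the continuity estimates of Schramm and Smirnov
\cite{SS}.

Identify each $\Omega_n$ with a fixed rectangle $S=[0,\ell]\times[0,1]$, using
its conformal map followed by a horizontal stretch by a factor tending to $1$.
Distances and balls refer to the maximum norm in $S$, unless we call them
Euclidean. An \emph{$(\eta,\rho)$-arm at $z$} is a path of one color from the
$\eta$-ball about $z$ to the complement of the $\rho$-ball. Put
\[
\theta(\eta,\rho)=\limsup_{n\to\infty}\,\sup_{z\in S}\,
\Pr[\text{there is an $(\eta,\rho)$-arm at $z$}].
\]

\begin{lemma}\label{l.arm}
The largest diameter of a hexagon of $\Omega_n$ tends to $0$. For each
$\rho>0$, we have $\theta(\eta,\rho)\to0$ as $\eta\to0$.
\end{lemma}

\begin{proof}
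By the Beurling estimate and Koebe's theorem (see \cite[Chapter~3]{Lawler}), a
connected subset of $\Omega_n$ of Euclidean diameter at most $t\,r(\Omega_n)$
has diameter $O(t^{1/2})$ after uniformization to the disk, and hence
$O(t^{1/4})$ in $S$. This proves the first claim.

Assume $2\eta<\rho<\min(\ell,1)/2$. Let $D_1$ be the infimum of the Euclidean
diameters of curves from the $\eta$-ball about $z$ to the complement of the
$\rho$-ball. By the same estimate, $D_1\to\infty$ as $n\to\infty$, uniformly in
$z$. Let $\Gamma$ be the family of relative boundaries in $S$ of the $t$-balls
about $z$, for $\eta<t<\rho$. Its extremal length is $O(1/\log(\rho/\eta))$.
Let $D_2$ be the infimum of the Euclidean diameters of its members.

Choose a curve of the first kind with Euclidean diameter at most $2D_1$. Every
member of $\Gamma$ meets it, and so has Euclidean length at least $D_2/2$
within Euclidean distance $D_2/2$ of it. The extremal length of $\Gamma$ is
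therefore at least $D_2^2/(4\pi(2D_1+D_2)^2)$. It follows that $D_2/D_1\to0$ as
$\eta\to0$, uniformly in $n$ and $z$.

Fix a member of $\Gamma$ of Euclidean diameter at most $2D_2$. Every arm meets
it, and hence crosses a fixed Euclidean annulus with radii $2D_2+1$ and
$D_1/3$. By RSW \cite{BR}, the probability of this is at most a constant times
a positive power of the ratio of the radii.
\end{proof}

A \emph{cut} of a marked hexagonal domain is a simple path of interior edges
joining two opposite sides. Discarding the strip on one side of a cut leaves a
marked hexagonal domain that has the cut as a side. By Lemma~\ref{l.arm}, any
horizontal or vertical segment across $S$ can be approximated by cuts,
uniformly as a curve. We say that subdomains $Q_n\subset\Omega_n$
\emph{approximate} a rectangle in $S$ if their four sides converge in this
sense to its sides.

\begin{lemma}\label{l.cut}
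Fix $k$. There is a function $\eps(\eta)$, tending to $0$ with $\eta$, with the
following property. If $Q_n$ is obtained from $Q_n'$ by one cut, and both
approximate rectangles whose sides are within $\eta$ of those of $S$, then
\[
\limsup_{n\to\infty}\bigl|\Pr[A(Q_n)\ge k]-\Pr[A(Q_n')\ge k]\bigr|
\le\eps(\eta).
\]
\end{lemma}

\begin{proof}
Since $A$ has the law of $M$, symmetry reduces us to cuts along the top and
along the right side. We drop the index $n$. Let $\xi_1,\xi_2,\dots$ be the
successive lowest crossings of $Q$, as in Section~\ref{s.red}. For large $n$,
each point of the cut can be joined across the discarded strip by a path of
diameter at most $2\eta$, which we call a \emph{bridge}.

\medskip\noindent\emph{A cut along the top.}
The $\xi_i$ are also the first lowest crossings of $Q'$, so $A(Q)\le A(Q')$. We
bound the probability that $A(Q)=i<A(Q')$, for each $i<k$. Condition on
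$\xi_1,\dots,\xi_i$, and let $U$ be the set of hexagons of $Q$ above them. Say
that the next color required is blue. On the event in question, $U$ contains no
blue crossing, but $Q'$ has a blue crossing $\xi$ above $\xi_i$.

Reveal the blue clusters of $U$ that touch the left side, together with their
neighbors in $U$. Let $z$ be the last point of the cut, going from left to
right, that these clusters touch; if there is none, let $z$ be the left end of
the cut. Consider the part of $\xi$ after its last visit to these clusters. It
uses only unrevealed hexagons, it starts in the strip to the left of $z$ or
within $3\eta$ of $z$, and it ends on the right side. It cannot cross the
revealed blue path from the left side to $z$. So it passes within $3\eta$ of
$z$, where the bridge is. If $z$ is in the left half of $S$, this produces a
$(3\eta,\ell/3)$-arm at $z$ among the unrevealed hexagons.

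Define $z'$ in the same way, exploring from the right. Since $U$ has no blue
crossing, $z$ precedes $z'$ along the cut. Hence, up to an error $o(1)$, either
$z$ is in the left half or $z'$ is in the right half. Summing over $i$, the
limit superior in the lemma is at most $2k\,\theta(3\eta,\ell/3)$.

\medskip\noindent\emph{A cut along the right side.}
Now $A(Q')\le A(Q)$. Suppose that $A(Q)\ge k$, and let $z_i$ be the endpoint of
$\xi_i$ on the cut. Fix a small $\rho>3\eta$. Outside an event of probability
at most $\theta(3\rho,\ell/3)+o(1)$, no $z_i$ is within $3\rho$ of the upper
right corner of $S$.

Given $\xi_1,\dots,\xi_i$, the hexagons above $\xi_i$ and those of the strip
are unrevealed. Except with conditional probability at most
$\theta(3\eta,\rho)+o(1)$, they contain no $(3\eta,\rho)$-arm at $z_i$. Apply
duality near $z_i$, in the part of $Q'$ above $\xi_i$ and the bridge from
$z_i$. As there is no arm of the opposite color, a path of the color of $\xi_i$
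joins $\xi_i$ to the right side of $Q'$.

If this happens for all $i\le k$, each $\xi_i$ extends to a crossing of $Q'$.
Paths of different colors cannot cross, so the extended crossings keep the
order of their left endpoints, and $A(Q')\ge k$. The limit superior is thus at
most $\theta(3\rho,\ell/3)+k\,\theta(3\eta,\rho)$. By Lemma~\ref{l.arm}, this
can be made arbitrarily small by choosing first $\rho$ and then $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.perc}]
We first show that $\Pr[A(\Omega_n)\ge k]\to C_k(s)$. It suffices to prove this
along a further subsequence of any given subsequence. Translate $\Omega_n$ so
that its center lies in the hexagon at the origin, and rescale by
$1/r(\Omega_n)$. By Koebe's theorem, we may assume that the maps
$S\to\Omega_n$ converge locally uniformly in the interior of $S$ to a conformal
map $\psi$.

Let $S_\eta$ be $S$ with a margin of width $\eta$ removed, and let $s_\eta$ be
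its cross-ratio. Make four cuts to obtain domains $Q_n$ approximating $S_\eta$.
The rescaled $Q_n$ converge to the Jordan domain $\psi(S_\eta)$. Its sides are
analytic, and we choose the cuts so that the exterior hexagons adjacent to
$Q_n$ form a simple circuit, as required in \cite{CN}. Let $\gamma_n$ be the
exploration path in $Q_n$ from the bottom left corner to the middle of the top,
with blue boundary on its left and yellow boundary on its right. By \cite{CN},
we may couple so that $\gamma_n$ converges a.s.\ to an SLE$_6$ curve $\gamma$.

For the upper bound, obtain $Q_n^-$ from $Q_n$ by a further cut at height
$1-2\eta$. Suppose that $A(Q_n^-)\ge k$. The path $\gamma_n$ must pass
$\xi_1,\dots,\xi_k$ in order. It can pass a blue crossing only at its right
end, and a yellow crossing only at its left end. So it makes $k$ alternating
visits to the right and left sides while still in $Q_n^-$. If this happens for
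infinitely many $n$, then $\gamma$ makes $k$ alternations. By
Theorem~\ref{t.sle},
\[
\limsup_{n\to\infty}\Pr[A(Q_n^-)\ge k]\le C_k(s_\eta).
\]

For the lower bound, obtain $Q_n^+$ from $Q_n$ by two further cuts, at distance
$2\eta$ from the left and right sides of $S$. If $\gamma$ makes $k$
alternations, then for all large $n$ the path $\gamma_n$ traverses $Q_n^+$
horizontally $k$ times before touching the top. These traversals are $k$
distinct interfaces of the kind counted in Lemma~\ref{l.red}(4). Hence
\[
\liminf_{n\to\infty}\Pr[A(Q_n^+)\ge k]\ge C_k(s_\eta).
\]

Each of $Q_n^\pm$ is obtained from $\Omega_n$ by at most six cuts. By
Lemma~\ref{l.cut}, every limit point of $\Pr[A(\Omega_n)\ge k]$ is within
$6\eps(2\eta)$ of $C_k(s_\eta)$. Let $\eta\to0$ and use the continuity of
$C_k$.

The van den Berg--Kesten inequality \cite{BR} gives
$\Pr[A\ge k]=\Pr[M\ge k]\le\Pr[M\ge1]^k$, and $\Pr[M\ge1]\to\cardy(s)<1$. Since
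$N\le A$ and $K\le A+1$, all the counts have uniformly exponential tails. So
moments converge, and we may pass to the limit in Lemma~\ref{l.red}. With
Corollary~\ref{c.inv}, this gives \eqref{e.main}.

In particular, $\frac12\Pr[K=1]\to F_1-2F_2+2F_3$, which is $\watts$ by
Lemma~\ref{l.watts}. Finally, Corollary~\ref{c.inv} with $j=3$ and $j=5$ gives
\[
\E N\to\sum_{k\ge1}C_{2k-1}=F_1+F_3,\qquad
\E\binom N2\to\sum_{k\ge2}(k-1)C_{2k-1}=F_3+F_5.\qedhere
\]
\end{proof}

\end{document}
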